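\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{Def}[prop]{Definition}
\newtheorem{nota}[prop]{Notation}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bm}{\mathbf m}\newcommand{\bn}{\mathbf n}
\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RE}{\operatorname{Re}}\newcommand{\IM}{\operatorname{Im}}

\begin{document}
\title{Resurgence in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Borel transforms of the perturbation series of lattice field
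theories in infinite volume, in any dimension. For a polynomial potential
with nondegenerate critical points and a weak coupling between sites, they
continue analytically along every path which avoids a countable set of
multi-instanton actions. For the $\phi^4$ model of large mass, the
singularities accumulate at twice the instanton action, so the pressure is
not endlessly continuable. For the $\phi^4$ model of arbitrary positive
mass, the singularities on the principal sheet lie in a closed countable
set of multi-instanton actions.
\end{abstract}

\section{Introduction}

\'Ecalle's theory of resurgence \cite{Eca} describes a divergent series
through the analytic continuation of its Borel transform. It is widely
expected to apply to the perturbation series of quantum field theory, with
singularities at the actions of the classical solutions called instantons
\cite{Lip}, \cite{tH}, \cite{Sti}, \cite{KoS2}. For integrals in finitely
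many variables this follows from Picard--Lefschetz theory \cite{Pha},
\cite{BH}, and zero-dimensional models are well understood \cite{FMQ},
\cite{BGKL}. For interacting fields, constructive methods give Borel
summability \cite{EMS} and the radius of convergence of the Borel transform
\cite{Spe}, \cite{MR}. We know of no earlier theorem for such a field in
infinite volume that describes the cut beyond the first singularity, or
reaches the other sheets.

The difficulty is a nonlinear one, since only quotients and logarithms of
partition functions have an infinite-volume limit. Sauzin \cite{Sau} proved
that such operations preserve resurgence, by estimating convolution
products uniformly in the number of factors. Kamimoto and Sauzin \cite{KS}
extended this to endlessly continuable germs. These results require
isolated singularities and give no control as the volume grows.

In this article we pass to infinite volume for scalar fields on $\Z^d$. We
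obtain continuation to all sheets when the coupling between sites is weak,
and continuation across the cut for the $\phi^4$ model of any mass. We also
show that the singularities are \emph{not} isolated. The usual definition
of resurgence is therefore too narrow for these theories, although the
expected correspondence with instantons holds. We do not treat the other
sheets at small mass, nor the continuum limit.

Our method is to give up uniform estimates. Near the origin, the Borel
transforms on tori of side $R$ converge exponentially fast in $R$. By the
three circles theorem, it is then enough to bound their continuation by a
\emph{power} of $R$. This allows us to work at couplings smaller than
$1/(C\log R)$, where the sum over instantons converges with no cancellation.
Several tools are borrowed: the anti-integrable limit \cite{AA},
Dobrushin's inductive form of the cluster expansion \cite{Dob}, the
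intermediate field (see \cite{Riv}), concentration-compactness \cite{Lio},
and Lipschitz deformations of cycles \cite{Sau}. Our iteration of the
Cauchy--Heine formula is in the spirit of \cite{BH} and \cite{KoS1}.

The article is organized in the following way.
\begin{enumerate}[--]
\item Section~\ref{s:main} states Theorem~\ref{t:main}, on general potentials.
\item Section~\ref{s:phi} states Theorems~\ref{t:sing} and~\ref{t:mass}, on the $\phi^4$ model.
\item Sections~\ref{s:crit}--\ref{s:cont} prove Theorem~\ref{t:main}, and
Sections~\ref{s:sing} and~\ref{s:mass} prove the other two.
\item An appendix contains two lemmas on complex measures.
\end{enumerate}

\section{The Borel transforms of a lattice field theory}\label{s:main}

\begin{nota}
We write $\D_\rho=\{|\zeta|<\rho\}$. The Borel transform of
$\tilde\Phi=c+\sum_{n\ge0}a_nz^{-n-1}$ is $\hat\Phi=\sum a_n\zeta^n/n!$.
The lattice $\Lambda$ is either $\Z^d$ or a torus $(\Z/R\Z)^d$, where
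$d\ge1$ and $R$ is large. Constants $C,c,K$ never depend on $R$.
\end{nota}

Let $V\in\C[X]$ have degree $r\ge3$, with $V(0)=V'(0)=0$. We assume that the
zeros of $V'$ are simple, and call $\cC$ the set of these zeros. Let
$J\colon\Z^d\to\C$ be even and finitely supported. The action is
\[
S(\phi)=\sum_xV(\phi_x)+\frac\kappa2\sum_{x,y}J(x-y)\phi_x\phi_y .
\]
A \emph{configuration} is a map $\sigma\colon\Lambda\to\cC$ with finite
support, and $|\sigma|$ is the size of its support. For small $\kappa$ there
is a critical point $\phi^\sigma$ of $S$ close to $\sigma$
(Lemma~\ref{l:crit}). We put $A_\sigma=S(\phi^\sigma)$ and, for
$\Lambda=\Z^d$,
\[
\Omega_N=\{A_{\sigma_1}+\dots+A_{\sigma_l}\mid l\ge0,\
|\sigma_1|+\dots+|\sigma_l|\le N\}.
\]
The corresponding set for the torus is denoted by $\Omega^R_N$.

Fix a square root of $V''(c)$ for each $c\in\cC$, and let $O$ be a polynomial
in finitely many $\phi_x$. On the torus, Laplace's method at $\phi^\sigma$
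gives a formal expansion $\tilde Z_\sigma[O]$ of
$\int Oe^{-zS}\dd\phi$. We set
\[
\tilde\Phi^R_{\sigma,O}=e^{zA_\sigma}\,\frac{\tilde Z_\sigma[O]}{\tilde Z_0[1]},
\qquad
\tilde p^R=\frac1{|\Lambda|}\log\frac{\tilde Z_0[1]}{Z_{\rm Gauss}},
\]
where $Z_{\rm Gauss}$ is the leading term of $\tilde Z_0[1]$. These are power
series in the coupling $1/z$. Their coefficientwise limits
$\tilde\Phi_{\sigma,O}$ and $\tilde p$ as $R\to\infty$ are the usual sums of
Feynman graphs on $\Z^d$. Thus $\tilde p$ is the series of the pressure,
$\tilde\Phi_{0,O}$ that of a correlation function, and $\sigma\ne0$ gives the
instanton sectors.

\begin{thm}\label{t:main}
There exist $\kappa_0,\rho>0$, depending only on $V$ and $J$, such that the
following holds for $|\kappa|<\kappa_0$.
\begin{enumerate}[(i)]
\item Each $\Omega_N$ is countable and compact.
\item For all $\sigma$ and $O$, the limit $\tilde\Phi_{\sigma,O}$ exists and
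$\hat\Phi_{\sigma,O}$ converges in $\D_\rho$. It continues analytically along
every path $\gamma$ which starts in $\D_\rho$, has length $\le n\rho$ for some
integer $n$, and is such that $A_\sigma+\gamma$ avoids $\Omega_{|\sigma|+n+2}$.
\item The same holds for $\hat p$, with $\sigma=0$.
\end{enumerate}
\end{thm}

\begin{rem}
Any path can be slightly moved so as to avoid $\Omega_N$. Hence there is no
natural boundary on any sheet. We assume neither that $V$ is real nor that
$0$ is a minimum, so multiple wells and false vacua are included.
\end{rem}

\section{Application to the $\phi^4$ model}\label{s:phi}

Take $V=\phi^2/2+\phi^4/4$, $J=-\Delta$ (the lattice Laplacian) and
$\kappa>0$. After rescaling the field, this is the model of mass $m$ and
coupling $\lambda$, with $\kappa=1/m^2$ and $z=m^4/\lambda$. Here
$\cC=\{0,\pm i\}$. All configurations with $|\sigma|=1$ have the same action
$A_1$, close to $-1/4$. We write $\tilde\Phi_\sigma=\tilde\Phi_{\sigma,1}$ and
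call $c_\sigma$ its constant term. The square roots of $V''(\pm i)$ are fixed
by~\eqref{e:quartic} below.

\begin{thm}\label{t:sing}
For all sufficiently small $\kappa>0$ the following holds.
\begin{enumerate}[(i)]
\item The set $\Omega=\bigcup\Omega_N$ is a closed countable subset of
$(-\infty,0]$, stable under addition. The germ $\hat p$ is holomorphic in
$\C\setminus(-\infty,A_1]$ and continues along every path which starts near
$0$ and avoids $\Omega$.
\item Let $\omega\in\Omega\setminus\{0\}$ not be a sum of two nonzero elements
of $\Omega$. Up to translation, there are finitely many configurations
$\sigma_1,\dots,\sigma_l$ of action $\omega$. For small $\xi$ with $\IM\xi>0$,
\[
\hat p(\omega+\xi)=\frac1{2\pi i}\sum_{j=1}^l
\Big(\frac{c_{\sigma_j}}{\xi}+\hat\Phi_{\sigma_j}(\xi)\log\xi\Big)
+\text{a germ holomorphic at }0.
\]
\item Every $A_\sigma\ne2A_1$ with $|\sigma|=2$ is a singular point of $\hat p$.
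There are infinitely many such points, and they accumulate at $2A_1$.
\end{enumerate}
\end{thm}

A germ is endlessly continuable \cite{CNP}, \cite{KS} if, for each $L$, it
continues along all paths of length $\le L$ which avoid some finite set.
By (iii), $\hat p$ is not endlessly continuable.

For arbitrary $\kappa>0$, put $H=1-\kappa\Delta\ge1$. An \emph{instanton} is a
nonzero solution $\psi\in\ell^2(\Z^d,\R^k)$, for some $k\ge1$, of
$(H\psi)_x=|\psi_x|^2\psi_x$. Its action is $I(\psi)=\frac14\sum|\psi_x|^4$.
When $k=1$, $i\psi$ is a critical point of $S$ with value $-I(\psi)$. Let
$\Sigma$ be the set of finite sums of instanton actions, including $0$.

\begin{thm}\label{t:mass}
For every $d\ge1$ and every $\kappa>0$, the set $\Sigma$ is closed and
countable, and $\hat p$ is holomorphic near $0$ and in
$\C\setminus(-\infty,0]$. It continues analytically, from above and from
below, across every point of $(-\infty,0)$ outside $-\Sigma$.
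\end{thm}

We do not claim that all the points of $-\Sigma$ are singular. In
particular, the instantons with $k\ge2$ may be an artefact of the proof.

\section{The critical points and their actions}\label{s:crit}

We now start the proof of Theorem~\ref{t:main}. The constant $\kappa_0$ will
be decreased finitely many times. We write $|\tau-\sigma|$ for the number of
sites at which two configurations differ.

\begin{lem}\label{l:crit}
For $|\kappa|<\kappa_0$, $S$ has a unique critical point $\phi^\sigma$ in a fixed
$\ell^\infty$-neighbourhood of $\sigma$. It is holomorphic in $\kappa$, and
\begin{gather}
\|\phi^\sigma-\sigma\|_\infty\le C|\kappa|,\qquad
\|\phi^\sigma-\sigma\|_1\le C|\kappa||\sigma|,\notag\\
\Big|A_\tau-A_\sigma-\sum_x\big(V(\tau_x)-V(\sigma_x)\big)\Big|
\le C|\kappa||\tau-\sigma|.\label{e:act}
\end{gather}
The coefficient of $\kappa^j$ in $\phi^\sigma_x$ depends only on the values of
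$\sigma$ within distance $Cj$ of $x$. It vanishes if these values are all $0$.
\end{lem}

\begin{proof}
Let $g_c$ be the local inverse of $V'$ with $g_c(0)=c$. The equation to be
solved is $\phi_x=g_{\sigma_x}(-\kappa(J\phi)_x)$, a contraction in
$\ell^\infty$ for small $\kappa$. Iterating from $\sigma$ gives the first bound
and the last two assertions. The iterates for $\sigma$ and $\tau$ differ by at
most $C|\tau-\sigma|$ in $\ell^1$, by induction, hence so do the limits. Since
$\phi^0=0$, the second bound follows. Finally
$\partial_\kappa A_\sigma=\frac12\sum_x\phi^\sigma_x(J\phi^\sigma)_x$, which
yields \eqref{e:act}.
\end{proof}

\begin{lem}\label{l:split}
Let $\sigma_n$ be configurations with $|\sigma_n|\le N$, either on $\Z^d$ or on
tori with $R_n\to\infty$. Along a subsequence, $\sigma_n$ is a union of
translates of fixed nonzero configurations $\tau_1,\dots,\tau_l$ of $\Z^d$ whose
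mutual distances tend to infinity, and $A_{\sigma_n}\to\sum A_{\tau_i}$.
\end{lem}

\begin{proof}
Choose a subsequence along which the size of the support and the values of
$\sigma_n$ are constant, and each difference of two points of the support is
constant or tends to infinity. This defines the $\tau_i$. The functions
$A_{\sigma_n}-\sum A_{\tau_i}$ are uniformly bounded for $|\kappa|<\kappa_0$. By
Lemma~\ref{l:crit}, each of their Taylor coefficients vanishes for large $n$.
\end{proof}

The set $\Omega_N$ is clearly countable. Lemma~\ref{l:split} shows that it is
compact, which proves Theorem~\ref{t:main}(i), and that
\begin{equation}\label{e:haus}
\max_{\omega\in\Omega^R_N}\dist(\omega,\Omega_N)\to0\qquad(R\to\infty).
\end{equation}

\section{The thimble integrals and their Stokes relations}\label{s:stokes}

From now on $\Lambda$ is a torus, unless otherwise stated. Choose an
increasing sequence $(\alpha_k)_{k\in\Z}$, with gaps $\le\pi/4$ and
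$\alpha_{k+n_0}=\alpha_k+2\pi$, which contains every $\alpha$ such that
$e^{i\alpha}(V(c')-V(c))>0$ for some $c,c'\in\cC$. Put
$\beta_k=(\alpha_k+\alpha_{k+1})/2$ and $h_k(\xi)=\RE(e^{i\alpha_k}\xi)$.

The thimble $\Gamma^k_c$ is the curve $s\in\R\mapsto c+\eta(s)$ defined by
\[
e^{i\beta_k}\big(V(c+\eta(s))-V(c)\big)=s^2,\qquad
\eta'(0)=e^{-i\beta_k/2}\sqrt2/\sqrt{V''(c)}.
\]
It meets no other critical point. Examining $s\to0$ and $s\to\infty$, we find
\begin{equation}\label{e:eta}
|\eta'(s)|\le C,\qquad |\eta(s)|^2+|\eta(s)|^r\le Cs^2.
\end{equation}
For $z$ in the sector $S_k=\{|\arg z-\beta_k|\le\pi/4,\ |z|\ge z_0\}$, let
$Z^k_\sigma[O]$ be the integral of $Oe^{-zS}\dd\phi$ over
$\prod_x\Gamma^k_{\sigma_x}$, and let $Z^k_\sigma=Z^k_\sigma[1]$.

\begin{prop}\label{p:bound}
If $z_0\ge1$ is large enough, $Z^k_0$ does not vanish in $S_k$. The function
$\Phi^k=e^{zA_\sigma}Z^k_\sigma[O]/Z^k_0$ is holomorphic in $(z,\kappa)$, has the
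asymptotic expansion $\tilde\Phi^R_{\sigma,O}$ in $S_k$, and satisfies
$|\Phi^k|\le C_OC^{|\sigma|}$.
\end{prop}

\begin{proof}
Put $t=\phi^\sigma-\sigma$ and translate the $x$-th contour by $t_x$, so that
$\phi_x=\phi_x^\sigma+\eta_x(s_x)$. Since $\phi^\sigma$ is critical,
\[
S(\phi)-A_\sigma=\sum_xU(\sigma_x+t_x,\eta_x)
+\frac\kappa2\sum_{x,y}J(x-y)\eta_x\eta_y,
\]
where $U(a,\eta)=V(a+\eta)-V(a)-V'(a)\eta$. We now regard $t$ as a free
parameter with $\|t\|_\infty\le t_0$. Let $W(\sigma,t)$ be the integral of the
exponential of $-z$ times the right-hand side, against
$\prod z^{1/2}\dd\eta_x$.

By \eqref{e:eta}, if $t_0$ and $\kappa_0$ are small, the one-site measure
\[
z^{1/2}\exp\big(-zU(\sigma_x+t_x,\eta_x)-z\kappa J(0)\eta_x^2/2\big)\dd\eta_x
\]
is bounded by $C|z|^{1/2}e^{-|z|s_x^2/2}\dd s_x$. Its mass $m_x$ satisfies
$C^{-1}\le|m_x|\le C$. This holds for $t_x=\kappa=0$ by Laplace's method, and
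then for small $t_0,\kappa_0$ by the Cauchy inequalities. Let $b$ be the size of
the support of $J$, and let $g_x=\exp(|z|s_x^2/(4b+4))$. From
$|e^w-1|\le|w|e^{|w|}$ we get
\[
|e^{-z\kappa J(x-y)\eta_x\eta_y}-1|\le C|\kappa|g_xg_y .
\]
Also $|O|\le C_O\prod g_x$, the product being over the sites on which $O$
depends. So Lemma~\ref{l:A1} applies to the normalized one-site measures. It
shows that inserting $O$ multiplies $|W|$ by at most $C_O$, and that
$C^{-1}\le|W/W_x|\le C$, where $W_x$ is the integral with the site $x$ removed.

Now $W_x$ does not depend on $(\sigma_x,t_x)$. Hence
$|W(\sigma,t)/W(0,t)|\le C^{|\sigma|}$. Moreover $\log|W/W_x|$ is bounded and
harmonic in $t_x$, so its gradient is bounded for $|t_x|\le t_0/2$. This gives
$|W(0,t)/W(0,0)|\le e^{C\|t\|_1}\le C^{|\sigma|}$ by Lemma~\ref{l:crit}, and the
bound follows. The asymptotic expansion is given by Laplace's method, because
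$\RE z(S-A_\sigma)\ge c|z|\sum s_x^2$ on the translated cycle.
\end{proof}

We use the Picard--Lefschetz formula in one variable \cite{Pha}. For
$\arg z=\alpha_k$, and relative to the regions where $\RE zV\to+\infty$, the
curve $\Gamma^{k-1}_c$ is homologous to
$\Gamma^k_c+\sum_{c'}\nu^k_{cc'}\Gamma^k_{c'}$. The integer $\nu^k_{cc'}$ vanishes
unless $e^{i\alpha_k}(V(c')-V(c))>0$. As $r>2$, we may apply this to each
variable in turn:
\begin{equation}\label{e:PL}
Z^{k-1}_\sigma[O]=\sum_\tau\nu_{\sigma\tau}Z^k_\tau[O],\qquad
\nu_{\sigma\tau}=\prod_{x:\,\tau_x\ne\sigma_x}\nu^k_{\sigma_x\tau_x}.
\end{equation}
Let $4\rho$ be the least nonzero value of $|V(c')-V(c)|$. It exists, since $V$
cannot have $r-1$ double zeros. By \eqref{e:act}, for small $\kappa_0$,
\begin{equation}\label{e:gap}
\nu_{\sigma\tau}\ne0\ \Longrightarrow\ h_k(A_\tau-A_\sigma)\ge2\rho|\tau-\sigma|.
\end{equation}

\begin{Def}
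A \emph{monomial} is a list $\bm=(\sigma_0,\dots,\sigma_l)$ of configurations,
with $l\ge0$ and $\sigma_1,\dots,\sigma_l\neq0$. We put
\[
|\bm|=\sum|\sigma_i|,\qquad a_\bm=\sum A_{\sigma_i},\qquad
F^k_\bm=Z^k_{\sigma_0}[O]\,Z^k_{\sigma_1}\cdots Z^k_{\sigma_l}/(Z^k_0)^{l+1}.
\]
\end{Def}

These functions are $n_0$-periodic in $k$, since all thimbles change
orientation after a full turn. They satisfy
$|F^k_\bm|\le C_OC^{|\bm|}|e^{-za_\bm}|$. Put $z_R=C_*\log R$, and let $\ell_k$
be the ray $\{\arg z=\alpha_k,\ |z|\ge z_R\}$. The constant $C_*$ is taken large
enough for the series below to be dominated by $\sum2^{-j}$.

\begin{lem}\label{l:stokes}
On $\ell_k$ we have
$F^{k-1}_\bm=F^k_\bm+\sum_{j\ge1}\sum_{\bn\in N_j}c_{j,\bn}F^k_\bn$. Here the
$N_j$ are finite sets of monomials, which depend on $\bm$ and $k$, and for
$\bn\in N_j$
\[
|\bn|\le|\bm|+j,\qquad h_k(a_\bn-a_\bm)\ge2j\rho,\qquad
\sum_{\bn\in N_j}|c_{j,\bn}|\le2^{|\bm|}(CR^d)^j.
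\]
\end{lem}

\begin{proof}
Substitute \eqref{e:PL} in each factor, and expand the denominators in powers
of $\sum_{\tau\ne0}\nu_{0\tau}Z^k_\tau/Z^k_0$. Each term is a monomial once the
factors $Z^k_0/Z^k_0$ are deleted. Let $j$ be the total number of changed sites.
The first two inequalities follow from the construction and \eqref{e:gap}.

Mark $j$ by a variable $y$, and put $B=CR^d$. Each numerator is majorized by
$(1-By)^{-1}$, and each inverted denominator by $(1-By)/(1-2By)$. The product
is majorized by $(1-2By)^{-l-1}$, whose coefficient of $y^j$ is at most
$2^l(4B)^j$. Finally $l\le|\bm|$.
\end{proof}

\section{Analytic continuation with polynomial bounds}\label{s:cont}

Let $c_k$ be the arc of the circle $|z|=z_R$ from $\ell_k$ to $\ell_{k+1}$. Put
\[
E^k_\bm(\zeta)=\int_{c_k}e^{\zeta z}F^k_\bm\,\dd z,\qquad
M^k_\bm(\zeta)=\int_{\ell_k}e^{\zeta z}F^k_\bm\,\dd z,\qquad
T^k_\bm=\sum_{j\ge1}\sum_{\bn\in N_j}c_{j,\bn}M^k_\bn .
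\]
The function $E^k_\bm$ is entire, and at most $R^K$ when $|\zeta|$ and $|\bm|$ are
bounded. The function $M^k_\bm$ is holomorphic in the half-plane $\Pi^k_\bm$ where
the \emph{margin} $\mu=h_k(a_\bm-\zeta)$ is positive, and
\begin{equation}\label{e:M}
|M^k_\bm(\zeta)|\le C_OC^{|\bm|}\mu^{-1}e^{-\mu z_R}.
\end{equation}
By Lemma~\ref{l:stokes}, the series $T^k_\bm$ converges normally, with a bounded
sum, wherever its terms of index $j$ have margin $\ge j\rho$. This is so when
$h_k(a_\bm-\zeta)>-\rho$. Turning the ray $\ell_{k-1}$ to $\ell_k$ gives
\begin{equation}\label{e:turn}
M^{k-1}_\bm=E^{k-1}_\bm+M^k_\bm+T^k_\bm\qquad\text{on }\Pi^{k-1}_\bm\cap\Pi^k_\bm .
\end{equation}
For $\bm=(\sigma)$ we also have the Cauchy--Heine formula
\begin{equation}\label{e:CH}
2\pi i\,\hat\Phi^R_{\sigma,O}(\xi)=\sum_{k\bmod n_0}(E^k_\bm+T^k_\bm)(A_\sigma+\xi),
\qquad\xi\in\D_\rho .
\end{equation}
Indeed, the $n$-th derivative at $0$ of the right-hand side is
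\[
\sum_k\Big(\int_{c_k}z^n\Phi^k\dd z+\int_{\ell_k}z^n(\Phi^{k-1}-\Phi^k)\dd z\Big).
\]
By Cauchy's theorem it is unchanged when the radius $z_R$ is increased. As the
radius tends to infinity, it tends to $2\pi i$ times the coefficient of
$z^{-n-1}$ in $\tilde\Phi^R_{\sigma,O}$.

\begin{prop}\label{p:cont}
Given $N$ and $\delta,D>0$, there is $K$ with the following property. Let
$|\bm|+n\le N$, and let $\gamma$ be a path in $\D_D$ of length $\le n\rho$.
\begin{enumerate}[(a)]
\item Suppose that $h_k(a_\bm-\gamma(0))\ge0$, and that the part of $\gamma$ beyond
arc length $\rho$ is at distance $\ge\delta$ from $\Omega^R_N$. Then $T^k_\bm$
continues along $\gamma$.
\item Suppose that $\gamma(0)\in\Pi^k_\bm$, and that all of $\gamma$ is at distance
$\ge\delta$ from $\Omega^R_N$. Then $M^k_\bm$ continues along $\gamma$.
\end{enumerate}
In both cases the value at the endpoint has modulus at most $R^K$.
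\end{prop}

\begin{proof}
We use induction on $n\ge0$, and let $K$ increase at each step.

(a) The terms of index $j$ start with margin $\ge2j\rho$. Those with $j>n$ keep a
margin $\ge j\rho$ in a neighbourhood of $\gamma$, so their sum is holomorphic and
bounded there. A term with $j\le n$ keeps a margin $\ge j\rho$ up to arc length
$j\rho$. If $\gamma$ has ended by then, we use \eqref{e:M}. Otherwise the rest of
$\gamma$ has length $\le(n-j)\rho$, and $|\bn|+(n-j)\le N$, so (b) applies with
$n-j$ in place of $n$. The coefficients of these terms have total size at most a
power of $R$.

(b) Cut $\gamma$ into at most $2n\rho/\delta+1$ pieces of length $\le\delta/2$. Let
$\zeta\in\Pi^k_\bm$ be the initial point of a piece. Since $a_\bm\in\Omega^R_N$, we
have $|a_\bm-\zeta|\ge\delta$. There is an interval of at most $n_0$ indices $k'$,
all with $\zeta\in\Pi^{k'}_\bm$, which contains $k$ and an index $k^*$ whose margin
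at $\zeta$ is at least $\delta\cos(\pi/8)$. By \eqref{e:turn}, $M^k_\bm-M^{k^*}_\bm$
is near $\zeta$ a signed sum of at most $n_0$ functions $E_\bm$ and $n_0$ functions
$T_\bm$. By (a), these continue along the whole rest of $\gamma$ with the required
bound. The function $M^{k^*}_\bm$ keeps a margin $\ge\delta/3$ on the piece. We
repeat the operation on each piece, and apply \eqref{e:M} at the endpoint.
\end{proof}

The next lemma turns polynomial bounds into convergence.

\begin{lem}\label{l:transfer}
Let $f_R$ be holomorphic in a disc $\D$, with $|f_{R+1}-f_R|\le Ce^{-cR}$ there.
Let $\gamma$ start in $\D$. Suppose that, for large $R$, $f_R$ continues along
$\gamma$ to the discs of centre $\gamma(t)$ and fixed radius $\delta$, and is bounded
there by $R^K$. Then these continuations converge uniformly on the discs of
radius $\delta/2$. In particular $\lim f_R$ continues along $\gamma$.
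\end{lem}

\begin{proof}
Suppose that $f_{R+1}-f_R=O(e^{-c'R})$ on some disc of centre $\gamma(t)$, for some
$c'>0$. By the three circles theorem the same holds on the disc of radius
$3\delta/4$, with a smaller $c'>0$. We go along $\gamma$ in finitely many steps of
length $\le\delta/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first show that the coefficient of $z^{-n}\kappa^j$ in $\tilde\Phi^R_{\sigma,O}$
is independent of $R$ for $R\ge C(j+1)$, where $C$ does not depend on $n$. By
Wick's theorem, the series is built from the logarithms of the Hessian
determinants and from connected graphs. The vertices are derivatives of $V$ at
$\phi^\sigma_x$, and the propagator is $(V''(\phi^\sigma)+\kappa J)^{-1}$. Expand all
of these in $\kappa$. Each step from one site to another costs a factor $\kappa$,
so by Lemma~\ref{l:crit} a connected term of order $\kappa^j$ involves a set of
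diameter $O(j)$. The terms which meet neither the support of $\sigma$ nor that of
$O$ cancel between numerator and denominator. The others do not depend on $R$ in
the stated range.

By \eqref{e:CH}, $f_R=\hat\Phi^R_{\sigma,O}$ is holomorphic in
$(\xi,\kappa)\in\D_\rho\times\D_{\kappa_0}$ and bounded by $R^K$. The Schwarz lemma in
$\kappa$ gives
\[
|f_{R+1}-f_R|\le2(R+1)^K(|\kappa|/\kappa_0)^{R/C-1}\qquad\text{on }\D_\rho .
\]
The constant terms converge for the same reason.

Let $\gamma$ be as in (ii), and put $N=|\sigma|+n+2$. By Lemma~\ref{l:split} and
\eqref{e:haus}, there is $\delta\in(0,\rho)$ such that, for large $R$, the torus
action $A_\sigma$ satisfies $\dist(A_\sigma+\gamma,\Omega^R_N)\ge2\delta$. Consider a
path made of $[0,\gamma(0)]$, an initial part of $\gamma$, and a segment of length
$\le\delta$. Its translate by $A_\sigma$ satisfies the hypotheses of
Proposition~\ref{p:cont}(a), with $n+2$ in place of $n$. By \eqref{e:CH},
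Lemma~\ref{l:transfer} applies. This proves (ii).

For (iii), take the energy density $O=V(\phi_0)+\frac\kappa2\phi_0(J\phi)_0$.
Translation invariance gives $\partial_z\tilde p^R=1/(2z)-\tilde\Phi^R_{0,O}$, that is,
\begin{equation}\label{e:energy}
\hat p^R(\zeta)=\big(\hat\Phi^R_{0,O}(\zeta)-\tfrac12\big)/\zeta .
\end{equation}
Since $0\in\Omega_N$, (iii) follows from (ii).
\end{proof}

\section{The singularities of the $\phi^4$ pressure}\label{s:sing}

We prove Theorem~\ref{t:sing}. The iteration of Lemma~\ref{l:crit} preserves
purely imaginary fields, so $A_\sigma$ is real. By \eqref{e:act} we may assume that
$|A_\sigma+|\sigma|/4|\le|\sigma|/40$. Every bounded part of $\Omega$ then lies in some
$\Omega_N$, and $\Omega\setminus\{0\}\subset(-\infty,A_1]$. Part (i) follows from
Theorem~\ref{t:main}.

\begin{proof}[Proof of (ii)]
The thimbles jump only at $\alpha\in\pi\Z$. Write $+$ for those with
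$0<\beta_k<\pi$, and $-$ for those with $\pi<\beta_k<2\pi$. The thimble of $0$ jumps
only at $\pi$, where it runs along the imaginary axis into $\pm i$. With suitable
orientations,
\begin{equation}\label{e:quartic}
\Gamma^-_0=\Gamma^+_0+\Gamma^+_i+\Gamma^+_{-i},\qquad\Gamma^-_{\pm i}=\Gamma^+_{\pm i}.
\end{equation}
Put $\Theta=|\Lambda|^{-1}\log\big(1+\sum_{\sigma\ne0}Z^+_\sigma/Z^+_0\big)$. The energy
density is $-|\Lambda|^{-1}\partial_z\log Z^\pm_0$, so its jump on the ray
$\arg z=\pi$ is $\Theta'$. From \eqref{e:CH}, \eqref{e:energy} and an integration by
parts,
\begin{equation}\label{e:theta}
\hat p^R(\zeta)=\text{an entire function}-\frac1{2\pi i}\int_{-z_R}^{-\infty}
e^{\zeta z}\Theta(z)\,\dd z .
\end{equation}
Expand the logarithm into monomials $\bm$ with $O=1$. As in
Section~\ref{s:cont}, those of large weight $|\bm|$ contribute a function which is
holomorphic near $\omega$. For each of the others, the ray can be turned through
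the upper half-plane without any jump. Its contribution is therefore holomorphic
outside the half-line $a_\bm-i[0,+\infty)$.

For $\bm=(\sigma)$, this contribution is $-M/(2\pi i|\Lambda|)$ up to an entire
function, where $M(\xi)=M^k_\bm(A_\sigma+\xi)$ and $0\le\alpha_k<\pi$. Applying
\eqref{e:turn} $n_0$ times and using \eqref{e:CH}, we see that $M$ increases by
$2\pi i\hat\Phi^R_\sigma$ after one clockwise turn in $\D_\rho$. Also
$M=-c^R_\sigma/\xi+O(\log\xi)$ as $\xi\to0$, where $c^R_\sigma$ is the constant term of
$\tilde\Phi^R_\sigma$. Hence
\begin{equation}\label{e:local}
M(\xi)+c^R_\sigma/\xi+\hat\Phi^R_\sigma(\xi)\log\xi\quad\text{is holomorphic in }\D_\rho .
\end{equation}

By Lemma~\ref{l:split}, an accumulation point of $\Omega$ is a sum of two nonzero
elements. The same is true of an action shared by infinitely many translation
classes. So $\omega$ is isolated in $\Omega$, and there are finitely many
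$\sigma_j$. Choose $\eps<\rho/4$ such that $\omega$ is the only point of $\Omega$ in
$|\zeta-\omega|\le2\eps$. By the same lemma, for large $R$, the only monomials of
$\Theta$ with $a_\bm$ in this disc are the $|\Lambda|$ translates of each $(\sigma_j)$.
Their actions tend to $\omega$.

Subtract from $\hat p^R$ the finite-volume version of the singular part in (ii).
By \eqref{e:theta} and \eqref{e:local}, the remainder is holomorphic in
$|\zeta-\omega|<2\eps$. By Lemma~\ref{l:transfer} it converges uniformly on the circle
$|\zeta-\omega|=\eps$, hence also inside. This proves (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
By \eqref{e:quartic} and the symmetry $\phi\mapsto-\phi$, the integrals of $e^{-zV}$
over $\Gamma^+_i$ and $\Gamma^+_{-i}$ are equal. So for $\kappa=0$ and $|\sigma|=2$ we
have $c_\sigma=V''(0)/V''(i)=-1/2$. Proposition~\ref{p:bound} and the Cauchy
inequalities give $c_\sigma=-1/2+O(\kappa)$, uniformly over $|\sigma|=2$.

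A point $\omega=A_\sigma\ne2A_1$ with $|\sigma|=2$ satisfies the hypothesis of (ii), and
all its $\sigma_j$ have weight $2$. The residues cannot cancel for small $\kappa$, so
$\omega$ is singular.

Let $\sigma^\pm$ take the value $i$ at $0$ and $\pm i$ at $(2n+1)e_1$. Both actions tend
to $2A_1$ as $n\to\infty$. It remains to show that they are different. Multiply by
$t\in[-1,1]$ the entries of $J$ which cross the hyperplane $x_1=n+\frac12$. The
contraction argument of Lemma~\ref{l:crit} still gives a critical point $\phi$ near
$\sigma^+$. It is purely imaginary and, by uniqueness, symmetric with respect to the
hyperplane. Its action $A(t)$ satisfies $A(1)=A_{\sigma^+}$. Changing the sign of
$\phi$ on one side shows that $A(-1)=A_{\sigma^-}$. Moreover
\[
A'(t)=\kappa\sum_{x_1=n}|\phi_x|^2 .
\]
If this were $0$, then $\phi$ would vanish on the layers $x_1=n$ and $x_1=n+1$. The
critical point equation would make it vanish on the layers $n-1,\dots,0$ in turn,
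whereas $\phi_0$ is close to $i$. So $A_{\sigma^-}<A_{\sigma^+}$.
\end{proof}

\section{Deformation of the integration cycle for arbitrary mass}\label{s:mass}

We prove Theorem~\ref{t:mass}. This section uses only Lemma~\ref{l:transfer} and the
appendix. We write $|\cdot|$ for the $\ell^2$ norm and
$q(U)=\frac14\sum U_x^2$. Functions on $\Lambda$ are identified with multiplication
operators.

\subsection{The set of instanton actions}

An instanton satisfies $|\psi|^2\le\sum|\psi_x|^4$, because $H\ge1$. Hence
$\sup|\psi_x|\ge1$ and $I(\psi)\ge1/4$.

For fixed $k$, instantons are critical points of a polynomial function on $\ell^2$
whose Hessian is Fredholm, and $I$ is the critical value. Lyapunov--Schmidt reduction
leads to a real-analytic function of finitely many variables, which is locally
constant on its critical set. As $\ell^2$ is separable, $\Sigma$ is countable. The next
lemma, applied with $f_n=Q_n$ and $Y_n=\Z^d$, shows that $\Sigma$ is closed.

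\begin{lem}\label{l:prof}
Work on $\Z^d$ or on tori with $R_n\to\infty$. Let $f_n$ and finitely many $\psi_{n,j}$ be
real functions, with $\sum_j|\psi_{n,j}|^2$ bounded and
$\sum_j|(H-f_n)\psi_{n,j}|^2\to0$. Let $Y_n$ contain the $n$-neighbourhood of the support
of $f_n$, and put $Q_n=1_{Y_n}\sum_j\psi_{n,j}^2$. If $|f_n-Q_n|\to0$, then every limit
point of $q(f_n)$ lies in $\Sigma$.
\end{lem}

\begin{proof}
The $Q_n$ are bounded in $\ell^1$. By successively extracting their largest remaining
values, we find a subsequence and mutually diverging sites $x^i_n$ such that
$Q_n(x^i_n+\cdot)\to Q^i\ne0$ pointwise and $q(Q_n)\to\sum_iq(Q^i)$. Here we use that a
remainder which is bounded in $\ell^1$ and small in $\ell^\infty$ is small in $\ell^2$.

Translate $x^i_n$ to the origin. Then $f_n\to Q^i\neq0$ pointwise, so $Y_n$ exhausts
$\Z^d$. Along a subsequence, the kernels $\sum_j\psi_{n,j}(x)\psi_{n,j}(y)$ converge
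pointwise to a positive trace class kernel. Its diagonal is $Q^i$, and its range lies in
$\ker(H-Q^i)$, which has finite dimension. So $Q^i_x=|\psi_x|^2$ for an instanton $\psi$,
and $q(Q^i)=I(\psi)\ge1/4$. In particular there are finitely many $Q^i$.
\end{proof}

Let $0<c\le1/2$ and $f\in\R^\Lambda$. Let $\mathcal V$ be the spectral subspace of $H-f$ for
$[-c,c]$, and let $Y$ be the $1/c$-neighbourhood of the support of $f$. For
$\psi\in\mathcal V$ we have $\langle f,\psi^2\rangle\ge|\psi|^2/2$. So the convex cone
generated by the vectors $1_Y\psi^2$, $\psi\in\mathcal V$, is closed. Let
$Q(f)=1_Y\sum_j\psi_j^2$ be the point of this cone nearest to $f$. Then
\begin{equation}\label{e:proj}
\begin{gathered}
\langle Q-f,\psi^2\rangle\ge0\quad(\psi\in\mathcal V),\qquad
\langle f,Q\rangle=|Q|^2=|f|^2-|f-Q|^2,\\
\|Q\|_1\le\textstyle\sum_j|\psi_j|^2\le2|f|^2 .
\end{gathered}
\end{equation}

\begin{lem}\label{l:gap}
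Given $L,\eta>0$, there is $c$ such that, for $R\ge1/c$ and $q(f)\le L$,
\[
|f-Q(f)|^2\ge c\big(\dist(q(f),\Sigma)-\eta|f|^2\big).
\]
\end{lem}

\begin{proof}
If $\|f\|_\infty<1/2$, then $\mathcal V=0$ and $Q=0$, and the inequality holds because
$0\in\Sigma$. So counterexamples with $c=1/n$ would satisfy $|f_n-Q_n|\to0$ and
$\dist(q(f_n),\Sigma)\ge\eta/4$. This contradicts Lemma~\ref{l:prof}.
\end{proof}

\subsection{Large and small fields}

Put $w=-z$, with $\arg w=-\pi$ for $z>0$. Write each $e^{-z\phi_x^4/4}$ as a Gaussian
average of $e^{zU_x\phi_x^2/2}$ over $U_x\in i\R$, and integrate over $\phi$. This gives
\begin{equation}\label{e:HS}
\cZ(w):=\frac{\int e^{-zS}\dd\phi}{Z_{\rm Gauss}}
=\frac{\int\det(1-H^{-1}U)^{-1/2}e^{-wq(U)}\dd U}{\int e^{-wq(U)}\dd U}.
\end{equation}
For real $u$ and $0<\theta<\pi$ we have $\|(H-e^{i\theta}u)^{-1}\|\le1/\sin\theta$. So the cycle
$(e^{i\theta}\R)^\Lambda$ continues $\cZ$ to the sector $|\arg w+2\theta|<\pi/2$. Let
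$p^R=|\Lambda|^{-1}\log\cZ$, with the branch which tends to $0$ at infinity.

\begin{Def}
Fix $\delta>0$, $\ell\ge0$, $M>0$ and $\lambda\in\C$ with $1\le|\lambda|\le2$. For
$u\in\R^\Lambda$, let $X=\{x\mid|u_x|>\delta\}$ and let $Y$ be its $\ell$-neighbourhood. A
Lipschitz map $U\colon\R^\Lambda\to\C^\Lambda$ is \emph{admissible} if:
\begin{enumerate}[--]
\item $U_x=\lambda u_x$ outside $Y$, and $U_Y$ depends only on $u_Y$ when $X$ is fixed;
\item the Jacobian determinant of $u_Y\mapsto U_Y$ is at most $(C|\Lambda|)^{|X|}$;
\item $|U|\le2|u|$ and $\|(H-U)^{-1}\|\le M$.
\end{enumerate}
\end{Def}

\begin{lem}\label{l:block}
Let $\mathcal S$ be a sector on which $|\arg(\lambda^2w)|\le\pi/2-\eps'$. Let $U$ be admissible,
with $\delta\le\delta_0(M,\eps')$. There exist a positive measure $\nu$ of mass $\le2$, and
functions $t$, $a$, $\Psi(\cdot,w)$ on its underlying space, with the following properties.
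\begin{enumerate}[(a)]
\item Each value of $(t,a)$ is a finite, possibly empty, sum of pairs $(q(u),q(U(u)))$.
\item $\Psi$ is holomorphic for $w\in\mathcal S$, $|w|\ge w_0$, and $|\Psi|\le C(R|w|)^{Ct}$.
\item Consider a ray of $\mathcal S$ on which the cycle $U(\R^\Lambda)$ computes the numerator
of \eqref{e:HS}, and on which $\RE(wa)\ge c'|w|t$ with $c'>0$. On this ray,
$p^R(w)=\int e^{-wa}\Psi\,\dd\nu$ for $|w|\ge C\log R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m(w)$ be the integral of $e^{-wU^2/4}$ over $\lambda[-\delta,\delta]$, and let
$m_\infty(w)$ be its integral over $\lambda\R$. For $|w|\ge w_0$ we have
$|m/m_\infty-1|\le1/2$. The normalized measure on the segment then has total variation at
most $M_0(\eps')$.

Fix $X$ and $u_Y$. Extend $u_Y$ and $U_Y$ by zero, and put $G=(H-U_Y)^{-1}$. Conjugating by
$e^{\mu\dist(x,x_0)}$, with $\mu$ small, changes $H$ by $O(\mu)$. So the entries of $G$ decay
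exponentially \cite{CT}, and its absolute row sums are at most $C(M)$. Let $U'$ be the part
of $U$ outside $Y$. Then
\[
\det(1-H^{-1}U)^{-1/2}=\det(1-H^{-1}U_Y)^{-1/2}
\exp\sum_{n\ge1}\frac1{2n}\operatorname{tr}(GU')^n .
\]
Write the traces as sums over closed walks, and group the walks by the set $B$ of sites
they visit. We obtain an interaction $W=(W_B)$ which satisfies the hypothesis of
Lemma~\ref{l:A2} if $\delta\le\delta_0$. Let $W^0$ be the interaction for $X=\emptyset$, and
let $G'$ be $G$ with the rows and columns in $Y$ replaced by zero. Telescoping the products
along the walks, and using $G-H^{-1}=GU_YH^{-1}$, we get
\[
\sum_B(2M_0)^{|B|}\sup|W_B-W^0_B|\le C\sum_{x,y}|(G'-H^{-1})_{xy}|
\le C(|Y|+\|U_Y\|_1).
\]

The part $X=\emptyset$ of \eqref{e:HS} is $\cZ_0=(m/m_\infty)^{|\Lambda|}Z(W^0)$, in the notation
of Lemma~\ref{l:A2}, and $|\log\cZ_0|\le C|\Lambda|$. The part corresponding to
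$X\ne\emptyset$, divided by $\cZ_0$, is the integral over $u_Y$ of $e^{-wq(U_Y)}$ times four
factors. These are the Jacobian, $m^{-|Y|}$, $Z(W)/Z(W^0)$ and $\det(1+GU_Y)^{1/2}$.

Put $t=q(u_Y)$ and $a=q(U_Y)$. Since $t\ge\delta^2|X|/4$, we have $|Y|\le Ct$. The operator
$GU_Y=GH-1$ has bounded norm and rank $\le|Y|$. By these facts and Lemma~\ref{l:A2}, each of
the four factors is at most $(R|w|)^{Ct}$.

For $C_1$ large, the measure $\nu_1=\sum_{X\ne\emptyset}R^{-C_1t}\dd u_Y$ has mass at most
$(1+R^{-C_1\delta^2/8})^{|\Lambda|}-1\le1/2$. Thus
\[
\cZ/\cZ_0=1+\int e^{-wa}\Psi_1\,\dd\nu_1,\qquad|\Psi_1|\le(R|w|)^{Ct}.
\]
On the ray in (c), the integrand has modulus $\le1$ for $|w|\ge C\log R$. Expand the
logarithm. We take for $\nu$ the sum of the product measures $\nu_1^{\otimes n}$, $n\ge1$, and
of a unit mass at which $t=a=0$ and $\Psi=|\Lambda|^{-1}\log\cZ_0$.
\end{proof}

\subsection{The deformed cycle}

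We want a cycle which avoids the zeros of $\det(H-U)$, and on which $\IM q<0$ except near
the instanton actions.

\begin{lem}\label{l:deform}
Let $L,\eta>0$, and let $c$ be as in Lemma~\ref{l:gap}. For every small $\eps>0$ there is $M$
with the following property. For all small $\delta$ and large $R$, there is an admissible map
$U=u+i\eps v(u)$, with $\lambda=1-i\eps$ and $v$ real, which computes \eqref{e:HS} on the ray
$\arg w=\pi/2-\eps$. It satisfies $|v|\le3|u|$, $\langle u,v\rangle\le q(u)/4$, and
\begin{equation}\label{e:down}
\langle u,v\rangle\le c\big(8\eta\,q(u)-\dist(q(u),\Sigma)\big)\qquad\text{if }q(u)\le L .
\end{equation}
\end{lem}

\begin{proof}
Put $h=\min(c\eta/2,1/16)$, and redefine $Q(f)=f$ when $q(f)>L$. Given $u$, let $f$ be the
following random vector with independent coordinates. If $|u_x|\le\delta$, then $f_x=0$.
Otherwise $f_x$ is one of the two multiples of $\delta$ adjacent to
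$u_x-\delta\operatorname{sgn}u_x$, and has this number as its mean. Thus $|f_x|\le|u_x|$ and
$\|u-f\|_\infty\le2\delta$. We define
\[
v(u)=\mathbb E\big[Q(f)+hf\big]-u .
\]
The law of each $f_x$ is Lipschitz in $u_x$, and $|Q(f)-f|\le2\sqrt L$. Hence the partial
derivatives of $v$ are bounded by a constant depending on $\delta$ and $L$. The term
$\mathbb E[Q(f)+hf]$ depends only on $u_X$, and is supported in the $1/c$-neighbourhood of $X$.
This gives the first two conditions of admissibility, with $\ell=1/c$.

Since $|Q(f)|\le|f|\le|u|$, we have $|v|\le3|u|$ and $\langle u,v\rangle\le h|u|^2\le q(u)/4$.
If $q(u)\le L$, then \eqref{e:proj} gives
\[
\langle u,Q+hf-u\rangle\le(h+4\delta)|u|^2-(|u|^2-|f|^2)-|f-Q|^2 .
\]
By Lemma~\ref{l:gap}, the last two terms add up to at most
$c\eta|u|^2-c\dist(q(u),\Sigma)$. This proves \eqref{e:down} when $8\delta\le c\eta$.

It remains to bound $(H-U)^{-1}$. We claim that, for some $M_1=M_1(c,h,L)$,
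\[
Q-f+hf+M_1(H-f)^2\ge h/4 .
\]
If $q(f)\le L$, the operator $Q-f+hf$ is bounded in terms of $L$, and its quadratic form is
$\ge h/2$ on $\mathcal V$ by \eqref{e:proj}. Also $(H-f)^2\ge c^2$ on $\mathcal V^\perp$, and the
claim follows. If $q(f)>L$, it follows from $hf=hH-h(H-f)\ge h/2-h(H-f)^2/2$.

Now replace $f$ by $u$ and take the expectation. With $B=H-u$, we get for small $\delta$
\begin{equation}\label{e:pos}
v+2M_1B^2\ge h/8,\qquad\|v-hu\|_\infty\le C(L).
\end{equation}
Let $g=(B-i\eps v)\psi$. The second inequality gives $|v\psi|\le h|B\psi|+C|\psi|$, whence
$|B\psi|\le2|g|+C\eps|\psi|$. Taking the imaginary part of $\langle g,\psi\rangle$ gives
$\eps|\langle v\psi,\psi\rangle|\le|g||\psi|$. Therefore
\[
h|\psi|^2/8\le|g||\psi|/\eps+2M_1(2|g|+C\eps|\psi|)^2 .
\]
For small $\eps$ this yields $|\psi|\le C|g|/\eps$. The constants do not depend on $\delta$.

The inequalities \eqref{e:pos} also hold for $hu$, hence for all convex combinations of $hu$ and
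$v$. This gives a Lipschitz homotopy from $((1+i\eps h)\R)^\Lambda$ to $U(\R^\Lambda)$ which avoids
the zeros of the determinant. Along it the integrand has Gaussian decay for
$\arg w=\pi/2-\eps$, because $v-hu$ is bounded and $h\le1/16$. Stokes's theorem for Lipschitz
chains (see \cite[Appendix]{Sau}) shows that the integral is unchanged.
\end{proof}

\subsection{End of the proof}

We work with $f_R(\xi)=-\hat p^R(-\xi)$, the Borel transform with respect to $w$, and check the
hypotheses of Lemma~\ref{l:transfer}.

\medskip\noindent\textbf{(a) Near the origin.}
Multiply the off-diagonal part of $H$ by a complex number $s$. The absolute row sums of
$H^{-1}$ stay bounded for $|s|\le s_0$, for some $s_0>1$. The coefficient of $z^{-n}$ in
$\tilde p^R$ is a sum over connected Wick contractions of $n$ vertices, divided by $n!$.
Summing over the positions along a spanning tree bounds it by $C^nn!$. So $f_R$ is bounded
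near $0$, uniformly in $R$ and $s$. Its Taylor coefficients in $s$ of order less than $R/C$ do not
depend on $R$. The Schwarz lemma gives $|f_{R+1}-f_R|\le Cs_0^{-R/C}$ at $s=1$.

\medskip\noindent\textbf{(b) In the cut plane.}
Apply Lemma~\ref{l:block} to the maps $U=e^{i\theta}u$, with $\ell=0$. It shows that $p^R$ is
holomorphic and bounded for $|w|\ge w_R=C\log R$, in each closed subsector of
$-5\pi/2<\arg w<\pi/2$. For fixed $R$, it has a Gevrey-$1$ expansion there, by Laplace's method
applied to \eqref{e:HS}. By Watson's theorem on sectors of opening greater than $\pi$ \cite{Bal},
\begin{equation}\label{e:hankel}
f_R(\xi)=\frac1{2\pi i}\int e^{\xi w}p^R(w)\,\dd w .
\end{equation}
The contour consists of an arc of $|w|=w_R$ and two rays on which $\RE(\xi w)<0$. So $f_R$ is
holomorphic in $\C\setminus[0,+\infty)$, and at most $R^K$ on each compact subset.

\medskip\noindent\textbf{(c) Across the cut.}
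Let $\xi_0>0$ with $g=\dist(\xi_0,\Sigma)>0$. Take $L=2\xi_0$ and $\eta=g/(32L)$ in
Lemma~\ref{l:deform}. Choose $\eps$ small, and then $\delta$ so small that Lemma~\ref{l:block}
applies in the sector $|\arg w-\pi/2|\le\eps$, with $\eps'=\eps/2$. We have
\[
q(U)=q(u)-\eps^2q(v)+i\eps\langle u,v\rangle/2 .
\]
The function $\dist(\cdot,\Sigma)$ is subadditive, because $\Sigma$ is stable under addition. So all
the pairs $(t,a)$ satisfy
\[
|\RE a-t|\le9\eps^2t,\qquad\IM a\le\eps t/8,\qquad
\IM a\le\tfrac{\eps c}2\big(8\eta L-\dist(t,\Sigma)\big)\ \text{ if }t\le L .
\]
In particular Lemma~\ref{l:block}(c) holds on the ray $\arg w=\pi/2-\eps$.

For $\eps<\arg\xi<\pi/2$, use in \eqref{e:hankel} the rays of arguments $-\pi$ and $\pi/2-\eps$. The
first ray and the arc contribute a function which is holomorphic for $\RE\xi>0$, with
polynomial bounds. The second ray contributes
\[
\frac1{2\pi i}\int\dd\nu\int e^{(\xi-a)w}\Psi\,\dd w .
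\]
Near $\xi=(1+i)\xi_0$, we turn this ray to $\arg w=\pi/2+\eps$ in the terms with $t<\xi_0$. The
extra arc contributes an entire function with polynomial bounds.

Let $\xi=\xi_0+iy$ with $0\le y\le\xi_0$. On the ray now in use,
\[
\RE\big(w(a-\xi)\big)/|w|\ge(|t-\xi_0|-9\eps^2t)\sin\eps-\IM a\cos\eps .
\]
For $t>L$ this is at least $\eps t/4$. For $t\le L$ it is at least $\eps cg/4$, because
$|t-\xi_0|+\dist(t,\Sigma)\ge g$ and $8\eta L=g/4$. So it is at least $c'(1+t)$, with $c'>0$, in a
fixed neighbourhood of the segment $[\xi_0,(1+i)\xi_0]$. If the constant in $w_R$ is large enough,
this decay dominates the bound $|\Psi|\le C(R|w|)^{Ct}$. Thus $f_R$ continues to that
neighbourhood and is at most $R^K$ there.

By (a), (b), (c) and Lemma~\ref{l:transfer}, $\lim f_R$ is holomorphic in the cut plane and
continues to $\xi_0$ from above. Its Taylor coefficients are real, so it also continues from
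below. Theorem~\ref{t:mass} is proved.\qed

\appendix
\section{Appendix: two lemmas on complex measures}

Both lemmas are variants of Dobrushin's inductive argument \cite{Dob}. We include proofs for
the forms that we need.

\begin{lem}\label{l:A1}
Consider a finite graph of degree $\le b$ with vertex set $X$. For each vertex let $\mu_x$ be a
complex measure of mass $1$, and let $g_x\ge1$ satisfy $\int g_x^{b+1}\dd|\mu_x|\le M$. For each edge
let $f_{xy}$ be a function of the two variables, with $|f_{xy}|\le\eps g_xg_y$. Put
\[
\Xi_Y=\int\prod_{xy\subset Y}(1+f_{xy})\prod_{x\in Y}\dd\mu_x .
\]
If $\eps\le\eps_0(b,M)$, then $|\Xi_Y/\Xi_{Y\setminus x}-1|\le1/2$ for $x\in Y\subset X$. If $O$ depends
on the variables in $X_0$ and $|O|\le\prod_{X_0}g_x$, then inserting $O$ in $\Xi_X$ multiplies its
modulus by at most $C^{|X_0|}$.
\end{lem}

\begin{proof}
Expand the product and isolate the connected component $\mathcal G$ of $x$. This gives
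\[
\Xi_Y=\Xi_{Y\setminus x}+\sum_{\mathcal G}\varrho(\mathcal G)\,\Xi_{Y\setminus\mathcal G},
\]
where $\mathcal G$ has $n\ge1$ edges and $|\varrho(\mathcal G)|\le(\eps M^2)^n$. There are at most $b^{2n}$
such graphs with $n$ edges. By induction on $|Y|$, we have
$|\Xi_{Y\setminus\mathcal G}/\Xi_{Y\setminus x}|\le2^n$. The first claim follows when
$\sum_{n\ge1}(2\eps M^2b^2)^n\le1/2$.

For the second, isolate the union of the components which meet $X_0$. There are at most
$2^{n+|X_0|}b^{2n}$ such unions with $n$ edges. Each contributes at most
$\eps^n(2M)^{2n+|X_0|}|\Xi_X|$.
\end{proof}

\begin{lem}\label{l:A2}
Let $\mu$ be a complex measure of mass $1$ and total variation $\le M_0$. Let $c_0>0$ satisfy
$M_0(e^{2c_0}-1)\le1/2$. Let $W=(W_B)_{B\subset X}$ be bounded functions, $W_B$ depending on the
variables in $B$, such that
\[
\sum_{B\ni x}(2M_0)^{|B|}\sup|W_B|\le c_0\qquad\text{for all }x\in X .
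\]
Then $Z(W)=\int\exp(\sum W_B)\,\dd\mu^X\ne0$. For two such families,
\begin{equation}\label{e:lip}
|\log Z(W)-\log Z(W')|\le\sum_B(2M_0)^{|B|}\sup|W_B-W'_B| .
\end{equation}
\end{lem}

\begin{proof}
We show by induction on $|X|$ that $Z(W)\ne0$, and that the normalized expectation of a function
$g$ of the variables in $B$ is at most $(2M_0)^{|B|}\sup|g|$. Integrating along the segment from
$W'$ to $W$ then gives \eqref{e:lip}.

Freeze the variable at $x$ to a value $s$. The resulting family $W^s$ on $X\setminus x$ satisfies the
hypothesis. By \eqref{e:lip} on $X\setminus x$, we have $|\log Z(W^s)-\log Z(W^{s'})|\le2c_0$. As
$Z(W)=\int Z(W^s)\,\dd\mu(s)$, it follows that $|Z(W)/Z(W^{s'})-1|\le1/2$ for every $s'$. Hence
$Z(W)\neq0$. Choosing $x\in B$, we bound the expectation of $g$ by
$2M_0\cdot(2M_0)^{|B|-1}\sup|g|$.
\end{proof}

\end{document}
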